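\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\CA}{$C^*$-algebra}

\title{Dynamical comparison for amenable \'etale groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every minimal amenable \'etale groupoid whose unit space has finite covering dimension has dynamical comparison. It follows that a separable simple nuclear \CA\ which has a Cartan subalgebra with finite dimensional spectrum is either stably finite or purely infinite. If the Cartan subalgebra is a diagonal and the algebra is not elementary, then the algebra is $\Z$-stable. In particular, every amenable, minimal, topologically free action of a countable non-amenable group on a finite dimensional compact metrizable space gives a Kirchberg algebra.
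\end{abstract}

\section{Introduction}

Dynamical comparison asks that a compact set can be moved, piece by piece, into any open set which is larger for all invariant measures. Since the work of Kerr \cite{K}, it has been the main route to $\Z$-stability of crossed products, a problem first solved for minimal homeomorphisms of finite dimensional spaces in \cite{TW}. After progress for special classes of groups (see \cite{Sz}, \cite{DZ}, \cite{KS} and \cite{N}), Glasner and Liu \cite{GL} recently treated all countably infinite amenable groups. They showed, in particular, that a free minimal action of such a group on a finite dimensional compact metrizable space has a $\Z$-stable crossed product.

Nuclearity, however, only requires the action, or the groupoid, to be amenable. For amenable minimal actions of non-amenable groups, pure infiniteness was first obtained from contraction properties of the action (\cite{LS}, \cite{AD}). In \cite{GGKN}, comparison was proved for all such actions of a large class of groups containing free subgroups, and the case of a general non-amenable group was left open. For ample groupoids, the dichotomy between stable finiteness and pure infiniteness was proved under the assumption that the type semigroup is almost unperforated (\cite{RS}, \cite{BoL}, \cite{RaS}; see also \cite{Ma}). Similarly, the $\Z$-stability theorem of \cite{MW} assumes almost elementariness, which includes comparison. The problem behind all of these results is whether amenability alone gives comparison.

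In this paper we solve this problem for finite dimensional unit spaces. We show that every minimal amenable \'etale groupoid with such a unit space has dynamical comparison (Theorem \ref{Tcomp}). The isotropy is arbitrary, the unit space need not be compact, and there need not be an invariant measure. Consequently, the behaviour of R\o rdam's example \cite{R} cannot occur in a separable simple nuclear \CA\ which has a Cartan subalgebra with finite dimensional spectrum (Theorem \ref{Tdich}), and the conclusion of \cite{GGKN} holds on finite dimensional spaces for all non-amenable groups (Corollary \ref{Cgroups}). We also prove that a separable simple non-elementary nuclear \CA\ which has a diagonal with finite dimensional spectrum is $\Z$-stable (Theorem \ref{TZ}). In the unital stably finite case, this is the converse of a theorem of X. Li \cite{Li} (see Corollary \ref{Cclass}).

One step of the proof is modelled on Lin's work on hereditary uniform property $\Gamma$ \cite{Lin}. There, a positive element is divided into $n+1$ small pieces, which are cut off at staggered levels and treated one after another. A small reserve of room is handed on from each piece to the next (Lemma 3.6 and Theorem 3.7 of \cite{Lin}). Elements of small oscillation then allow divisibility to pass to hereditary subalgebras. In Section 4 we adapt this use of a reserve to the Cartan subalgebra, where oscillation zero is supplied by finite dimensionality. This shows that it is enough to have a comparison theorem which loses a constant factor: the loss is in the room that a piece needs, not in the room that it occupies, so one small reserve serves all the pieces. For group actions, reductions of this kind also appear in \cite{KS} and \cite{N}.

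The main new ingredient is the comparison theorem with a constant loss (Theorem \ref{Tbdd}), which does not need minimality. The inequality between measures gives a fractional matching. We cancel cycles until its support has few edges on every set of bounded size. Amenability then gives an orientation of the support with bounded out-degree, and this allows the matching to be rounded. Rounding through forests is classical for finite graphs \cite{LST}, and cycle cancellation is used for measurable matchings in \cite{BKS}.

\section{Preliminary}

\begin{df}\label{Dgpd}
Throughout, $\G$ is a second countable, locally compact, Hausdorff \'etale groupoid with unit space $X$ and with source and range maps $s$ and $r.$ A bisection is a set $U\subset\G$ on which $s$ and $r$ are injective. We put $\theta_U=r\circ(s|_U)^{-1}.$ The groupoid is minimal if every orbit is dense. It is topologically principal if the points with trivial isotropy are dense, and principal if all points have trivial isotropy.

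For a function $f$ on $\G,$ put
$$
s_*f(x)=\sum_{s(\gamma)=x}f(\gamma),\qquad r_*f(x)=\sum_{r(\gamma)=x}f(\gamma).
$$
Both operations map $C_c(\G)$ into $C_c(X).$ A Borel measure $\mu$ on $X$ is invariant if it is preserved by $\theta_U$ for every open bisection $U.$ In that case $\int s_*f\,d\mu=\int r_*f\,d\mu$ for all Borel $f\ge0.$
\end{df}

\begin{df}[see \cite{ADR}]\label{Dam}
The groupoid $\G$ is amenable if, for every compact $S\subset\G$ and $\ep>0,$ there is $\xi\in C_c(\G)_+$ such that $r_*\xi\le1,$ $r_*\xi=1$ on $s(S)\cup r(S),$ and
\begin{equation}\label{Eam}
\sum_{r(\eta)=s(\gamma)}|\xi(\eta)-\xi(\gamma\eta)|<\ep\quad\text{for all }\gamma\in S.
\end{equation}
\end{df}

\begin{df}\label{Dtwist}
We fix a twist $\Sigma$ over $\G,$ viewed as a Fell line bundle; it may be trivial. Denote by $\E:C^*_r(\G,\Sigma)\to C_0(X)$ the canonical faithful conditional expectation. The bounded Borel sections with relatively compact support form a $*$-algebra under convolution. The regular representations give it a $C^*$-norm which extends the reduced norm. For a section supported in a bisection, this norm is the supremum norm.

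An open bisection is \emph{trivializing} if the bundle has a continuous section of modulus one over it. Such bisections form a basis of $\G$ which is closed under products, inverses and open subsets.
\end{df}

\begin{df}[cf.\ \cite{K}]\label{Dcomp}
Let $K\subset X$ be compact and $B\subset X$ be open. We write $K\prec_mB$ if there are $m$ finite families of trivializing open bisections such that the sources of all these bisections cover $K$ and, within each family, the ranges are pairwise disjoint subsets of $B.$ We write $K\prec B$ when $m=1.$

A minimal groupoid has \emph{dynamical comparison} if $K\prec B$ whenever $B\ne\emptyset$ and $\mu(K)<\mu(B)$ for all non-zero invariant Radon measures $\mu.$ For the trivial twist, this is the usual notion.
\end{df}

\begin{nota}\label{Ndim}
Dimension means covering dimension. We use two standard facts about a compact metrizable space $Z$ with $\dim Z\le d.$

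(a) Every open cover of $Z$ has a finite open refinement which is a union of $d+1$ families of pairwise disjoint sets. If $Z\subset X,$ the same holds for covers of $Z$ by open subsets of $X.$

(b) Every continuous map $Z\to\R^{d+1}$ is a uniform limit of continuous maps which omit $0.$
\end{nota}

We quote the following two results.

\begin{thm}[\cite{Ku}, \cite{Ren}, \cite{T}, \cite{BL}]\label{TCartan}
The Cartan pairs $(A,C_0(X))$ with $A$ separable are exactly the pairs $(C^*_r(\G,\Sigma),C_0(X))$ with $\G$ topologically principal. The Cartan subalgebra is a diagonal if and only if $\G$ is principal. The algebra $A$ is simple if and only if $\G$ is minimal. It is nuclear if and only if $\G$ is amenable, and then it satisfies the UCT.
\end{thm}

\begin{thm}[\cite{HO} in the unital case, \cite{CLS} in general]\label{THO}
Let $A$ be a separable simple non-elementary nuclear \CA. Suppose that, for every finite ${\cal F}\subset A,$ $\ep>0,$ $n\in\N$ and $b,c\in A_+\setminus\{0\},$ there is a c.p.c.\ order zero map $\varphi:M_n\to A$ such that

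{\rm (1)} $\|[\varphi(y),a]\|<\ep$ for all $a\in{\cal F}$ and all contractions $y\in M_n,$ and

{\rm (2)} $(b^{1/2}(1-\varphi(1))b^{1/2}-\ep)_+\lesssim c.$

\noindent Then $A$ is $\Z$-stable.
\end{thm}

Here $\lesssim$ is Cuntz subequivalence. The next lemma is well known.

\begin{lem}\label{LCuntz}
Let $A=C^*_r(\G,\Sigma).$

{\rm (1)} If $e\in C_c(X)_+,$ $g\in C_0(X)_+$ and $\supp e\prec\{g>0\},$ then $e\lesssim g$ in $A.$

{\rm (2)} If $\G$ is topologically principal and $c\in A_+\setminus\{0\},$ then $g\lesssim c$ for some non-zero $g\in C_c(X)_+.$
\end{lem}

\begin{proof}
(1) Let $U_1,\dots,U_l$ witness the relation, and let $w_i$ be a continuous section of modulus one over $U_i.$ Choose $p_i\in C_c(s(U_i))_+$ with sum $1$ on $\supp e,$ and put $x=\sum_iw_i(p_ie)^{1/2}.$ The ranges are disjoint, so $x^*x=e.$ Also $kx=x$ for some $k\in C_c(\{g>0\})_+.$ Hence $e\sim xx^*\lesssim k\lesssim g.$

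(2) We may assume that $\|\E(c)\|=1.$ Choose a compactly supported continuous section $c'$ with $\|c-c'\|<1/4,$ and a point $x$ with trivial isotropy and $\E(c)(x)>3/4.$ The support of $c'-\E(c')$ is a compact subset of $\G\setminus X.$ So $e(c'-\E(c'))e=0$ for some $e\in C_c(X)$ with $0\le e\le1$ and $e(x)=1.$ Then $\|ece-e^2\E(c)\|<1/2.$ Thus $g=(e^2\E(c)-1/2)_+$ is non-zero and $g\lesssim ece\lesssim c.$
\end{proof}

\section{Comparison with bounded multiplicity}

In this section, $\dim X\le d<\infty,$ $\kappa=d+1,$ and $K\subset X$ is a non-empty compact set. We do not assume that $\G$ is minimal.

\begin{df}
Let $\Omega\subset\G$ be open. A \emph{plan} in $\Omega$ is a Borel function $f:\G\to[0,\infty)$ which vanishes off $\Omega$ and satisfies
$$
s_*f>1\ \text{ on }K\qquad\text{and}\qquad r_*f<1\ \text{ on }X.
$$
We say that $\Omega$ is \emph{admissible} if it has a plan which belongs to $C_c(\Omega).$ In that case it contains an admissible open set whose closure is a compact subset of $\Omega.$
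\end{df}

\begin{lem}\label{Ldual}
If $\Omega$ is not admissible, then there are finite positive measures $\alpha\ne0$ on $K$ and $\beta$ on $X$ such that $\beta(X)\le\alpha(K)$ and
\begin{equation}\label{Edual}
\int s_*f\,d\alpha\le\int r_*f\,d\beta
\end{equation}
for all Borel $f\ge0$ which vanish off $\Omega.$ In particular, every open set which has a plan is admissible.
\end{lem}

\begin{proof}
In $C(K,\R)\oplus C_0(X,\R),$ the convex cone $\{(s_*f|_K,r_*f):f\in C_c(\Omega)_+\}$ misses the open convex set $O=\{(g,h):g>1,\ h<1\}.$ By the Hahn--Banach theorem, there is a non-zero functional $(g,h)\mapsto\int g\,d\alpha-\int h\,d\beta$ which is at most $0$ on the cone and positive on $O.$ We stay in $O$ if we increase $g$ or decrease $h.$ Hence $\alpha,\beta\ge0.$ Taking the infimum over $O$ gives $\beta(X)\le\alpha(K),$ and so $\alpha\ne0.$

The two sides of \eqref{Edual} define Radon measures on $\Omega.$ The inequality therefore passes from $C_c(\Omega)_+$ to Borel functions. If $f$ were a plan in $\Omega,$ we would obtain $\alpha(K)<\int s_*f\,d\alpha\le\beta(X),$ a contradiction.
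\end{proof}

\begin{df}\label{Dsparse}
We regard a finite set $F\subset\G$ as a bipartite multigraph. Its left vertices are the points of $s(F),$ its right vertices are the points of $r(F),$ and $\gamma\in F$ joins the left vertex $s(\gamma)$ to the right vertex $r(\gamma).$ Thus it has $v(F)=|s(F)|+|r(F)|$ vertices. We call $F$ \emph{crowded} if $|F|>\kappa\,v(F).$ A subset of $\G$ is \emph{$n$-sparse} if it contains no crowded set $F$ with $v(F)\le n.$

An \emph{assignment} for $F$ gives each edge to one of its two vertices in such a way that no vertex receives more than $\kappa$ edges. By Hall's marriage theorem, $F$ has an assignment if and only if it has no crowded subset.
\end{df}

\begin{lem}\label{Lsparse}
For every $n\ge0,$ every admissible open set contains an admissible open set which is $n$-sparse.
\end{lem}

\begin{proof}
We use induction on $n.$ The case $n=0$ is trivial. For the inductive step, we may assume that $\Omega$ is admissible and that $S=\overline\Omega$ is compact and $(n-1)$-sparse. Put $m=\kappa n+1.$ For $z=(z_1,\dots,z_m)\in S^m,$ write $F_z=\{z_1,\dots,z_m\},$ and let
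$$
Z=\{z\in S^m:\ |F_z|=m\ \text{ and }\ v(F_z)\le n\}.
$$
If $z\in Z,$ then $F_z$ is crowded, and so is one of its connected components. Since $S$ is $(n-1)$-sparse, $F_z$ is connected and $v(F_z)=n.$ Any crowded subset of $S$ with at most $n$ vertices has exactly $n$ vertices, and hence contains some $F_z$ with $z\in Z.$ So it suffices to find an admissible open subset of $\Omega$ which contains no such $F_z.$

\emph{Step 1: $Z$ is compact.} Suppose that $z^{(k)}\in Z$ converge to $z\in S^m.$ By passing to a subsequence, we may assume that the incidence pattern of $z^{(k)}$ does not depend on $k.$ (By this we mean the two partitions of $\{1,\dots,m\}$ given by equality of sources and by equality of ranges.) Then $v(F_z)\le n.$ Since $s$ and $r$ are locally injective, two distinct edges of $z^{(k)}$ with a common vertex have distinct limits.

Suppose that $z_i=z_j$ for some $i\ne j.$ Then $z_i^{(k)}$ and $z_j^{(k)}$ have distinct sources, so $v(F_z)<n.$ Hence $F_z$ has an assignment. Give each $z_l^{(k)}$ to its left or right vertex according to the choice made for $z_l.$ By the last sentence of the previous paragraph, this is an assignment for $F_{z^{(k)}}.$ That is impossible, since $F_{z^{(k)}}$ is crowded. So $z\in Z.$

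\emph{Step 2: the local structure of $Z.$} Distinct vertices remain distinct under a small perturbation, and $v(F_z)=n$ throughout $Z.$ Hence the incidence pattern is locally constant on $Z.$ Each point of $Z$ therefore has a compact neighbourhood $Z_0$ in $Z$ with the following properties: the pattern is constant on $Z_0,$ each coordinate stays in one open bisection, and distinct vertices on the same side stay in disjoint subsets of $X.$

On $Z_0,$ the position of a vertex determines the edges at that vertex. By connectedness, it determines the whole tuple. It follows that $Z_0$ embeds in $X,$ so $\dim Z_0\le d.$ It also follows that the bipartite graphs $F_z,$ $z\in Z_0,$ are pairwise vertex-disjoint. In particular, $(z,i)\mapsto z_i$ is a homeomorphism from $Z_0\times\{1,\dots,m\}$ onto a compact set $T\subset\G.$

By Step 1, finitely many such sets $Z_0$ cover $Z.$ We treat them one at a time. So it remains to show that every admissible $\Omega'\subset\Omega$ has an admissible open subset which contains no $F_z$ with $z\in Z_0.$

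\emph{Step 3: cancelling cycles.} Choose $f\in C_c(\Omega')_+$ and $\dt>0$ such that $s_*f\ge1+\dt$ on $K$ and $r_*f\le1-\dt.$ Fix $z\in Z_0.$ Consider the non-negative weights on $\{i:f(z_i)>0\}$ which have the same sum at every vertex as $i\mapsto f(z_i).$ Choose one, $w_z,$ whose support $I_z$ is minimal. Then $I_z$ is a forest. Indeed, a cycle has even length, so we could alternately add and subtract a constant along it until one weight vanished. Thus $|I_z|\le n-1.$

Let $N_z$ be the open set of those $z'\in Z_0$ such that
$$
z'_i\in\Omega'\ \text{ for all }i\in I_z\qquad\text{and}\qquad\sum_{i=1}^m|f(z'_i)-f(z_i)|<\dt.
$$
It contains $z.$ Choose a finite open cover $\{O_k\}$ of $Z_0$ such that $O_k\subset N_{z(k)}$ for some $z(k)\in Z_0,$ and such that each point lies in at most $\kappa$ of the sets. Put
$$
T'=\bigcup_k\{z_i:\ z\in O_k,\ i\in I_{z(k)}\}\qquad\text{and}\qquad\Omega''=\Omega'\setminus(T\setminus T').
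$$
Then $T'$ is open in $T$ and is contained in $\Omega'.$ So $\Omega''$ is open and $\Omega''\cap T=T'.$ For $z\in Z_0,$ we have $|F_z\cap\Omega''|\le\kappa(n-1)<m.$

Define $f'=f$ off $T.$ For $z\in Z_0,$ define $f'(z_i)=w_{z(k)}(i),$ where $k$ is the least index with $z\in O_k.$ Then $f'$ is Borel and vanishes off $\Omega''.$ The graphs $F_z$ are vertex-disjoint, so $|s_*f'-s_*f|<\dt$ and $|r_*f'-r_*f|<\dt$ at every point. Thus $f'$ is a plan in $\Omega''.$ By Lemma \ref{Ldual}, $\Omega''$ is admissible.
\end{proof}

The next lemma is the only place in this section where amenability is needed.

\begin{lem}\label{Lorient}
Suppose that $\G$ is amenable, and let $S_0\subset\G$ be compact. Then there is $n\in\N$ with the following property. Every compact $n$-sparse set $S\subset S_0$ is a union of compact sets $S_1$ and $S_2$ such that $s$ is at most $4\kappa$-to-one on $S_1$ and $r$ is at most $4\kappa$-to-one on $S_2.$
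\end{lem}

\begin{proof}
Choose $\xi$ as in Definition \ref{Dam} for $S_0$ and $\ep=1/2.$ Put $Q=\supp\xi$ and $Q_x=Q\cap s^{-1}(x).$ Choose $n\ge2\sup_x|Q_x|.$ Given $S,$ consider the compact set of composable pairs
$$
P=\{(\gamma,\eta)\in\G^{(2)}:\ \gamma\in S,\ \eta\in Q,\ \gamma\eta\in Q\}.
$$
We claim that there is a continuous function $o:P\to[0,1]$ such that, for every $\zeta\in Q,$
\begin{equation}\label{Eo}
\sum_{(\gamma,\eta)\in P,\ \eta=\zeta}o(\gamma,\eta)\le\kappa\qquad\text{and}\qquad
\sum_{(\gamma,\eta)\in P,\ \gamma\eta=\zeta}(1-o(\gamma,\eta))\le\kappa.
\end{equation}

The map $\pi(\gamma,\eta)=s(\eta)$ is a local homeomorphism $\G^{(2)}\to X.$ Each sum in \eqref{Eo} is taken inside a single fibre $P_x=P\cap\pi^{-1}(x),$ and these fibres are finite. Fix $x.$ The arrows of $S$ with source and range in $r(Q_x)$ form a finite graph with at most $n$ vertices. It has an assignment, since $S$ is $n$-sparse. For $(\gamma,\eta)\in P_x,$ put $o_x(\gamma,\eta)=1$ if $\gamma$ is given to its left vertex, and $o_x(\gamma,\eta)=0$ otherwise. This solves \eqref{Eo} on $P_x.$

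Choose disjoint open neighbourhoods of the points of $Q_x.$ Then choose disjoint open neighbourhoods $N_p\subset\G^{(2)}$ of the points $p\in P_x,$ on which $\pi$ is injective, and which the maps $(\gamma,\eta)\mapsto\eta$ and $(\gamma,\eta)\mapsto\gamma\eta$ send into the corresponding neighbourhoods just chosen. Since $P$ is compact, $P_{x'}\subset\bigcup_pN_p$ for all $x'$ near $x.$ This gives an injection $P_{x'}\to P_x.$ It preserves both the relation of having the same $\eta$ and that of having the same $\gamma\eta.$ Hence the function which equals $o_x(p)$ on $N_p$ solves \eqref{Eo} over a neighbourhood of $x.$ The conditions \eqref{Eo} are convex, so a partition of unity on $\pi(P)$ proves the claim.

Put $\omega(\gamma,\eta)=\min\{\xi(\eta),\xi(\gamma\eta)\}.$ For $\gamma\in S,$ define
$$
u_1(\gamma)=\sum_{\eta}\omega(\gamma,\eta)o(\gamma,\eta),\qquad u_2(\gamma)=\sum_\eta\omega(\gamma,\eta)(1-o(\gamma,\eta)).
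$$
The summands, extended by zero off $P,$ are continuous and compactly supported on $\{(\gamma,\eta)\in\G^{(2)}:\gamma\in S\}.$ So $u_1$ and $u_2$ are continuous on $S.$ By \eqref{Eam}, $u_1+u_2>1/2.$ By \eqref{Eo}, for every $x\in X,$
$$
\sum_{\gamma\in S,\ s(\gamma)=x}u_1(\gamma)\le\kappa\,r_*\xi(x)\le\kappa,\qquad
\sum_{\gamma\in S,\ r(\gamma)=x}u_2(\gamma)\le\kappa\,r_*\xi(x)\le\kappa.
$$
Take $S_i=\{\gamma\in S:u_i(\gamma)\ge1/4\}.$
\end{proof}

\begin{thm}\label{Tbdd}
Suppose that $\G$ is amenable and $\dim X\le d.$ Put $L=8(d+1)^2.$ Let $K\subset X$ be compact and $B\subset X$ be open. Suppose that $\mu(K)<\mu(B)$ for every invariant Borel measure $\mu$ with $\mu(K)>0$ and $\mu(B)<\infty.$ Then $K\prec_LB.$
\end{thm}

\begin{proof}
We first show that $r^{-1}(B)$ is admissible. Suppose not, and take $\alpha$ and $\beta$ from Lemma \ref{Ldual}. For an open bisection $U,$ put $\alpha_U(E)=\alpha(\theta_U^{-1}(E)).$ Let $\mu$ be the supremum of all the measures $\alpha_U.$ Thus $\mu(E)$ is the supremum of the sums $\sum_i\alpha_{U_i}(E_i)$ over finite Borel partitions $\{E_i\}$ of $E$ and open bisections $U_i.$

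If $W$ is an open bisection and $E\subset s(W)$ is Borel, then $\alpha_{WU}(\theta_W(E))=\alpha_U(E).$ So $\mu(\theta_W(E))\ge\mu(E),$ and by symmetry $\mu$ is invariant. Taking $U=X$ gives $\mu\ge\alpha.$ For Borel $E\subset B,$ apply \eqref{Edual} to the indicator function of $U\cap r^{-1}(E).$ This gives $\alpha_U(E)\le\beta(E).$ Hence
$$
\mu(B)\le\beta(X)\le\alpha(K)\le\mu(K),
$$
which contradicts the hypothesis.

Choose a relatively compact admissible open set $\Omega\subset r^{-1}(B).$ Let $n$ be given by Lemma \ref{Lorient} for $S_0=\overline\Omega.$ By Lemma \ref{Lsparse}, there is a plan $f\in C_c(\Omega)$ whose support $S$ is $n$-sparse. Write $S=S_1\cup S_2$ as in Lemma \ref{Lorient}, and put
$$
C=S_2\cup\{\gamma:f(\gamma)\ge1/(4\kappa)\}.
$$
This is a compact subset of $r^{-1}(B).$ Since $r_*f<1,$ the map $r$ is at most $8\kappa$-to-one on $C.$ If $x\in K\setminus s(S_2),$ then at most $4\kappa$ arrows of $S$ have source $x,$ and their weights add up to more than $1.$ So one of them lies in $C.$ Thus $K\subset s(C).$

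By compactness of $C,$ each $y\in r(C)$ has an open neighbourhood $O_y\subset B$ such that $C\cap r^{-1}(O_y)$ is covered by $8\kappa$ trivializing open bisections. Refine this cover of $r(C)$ into $\kappa$ families of pairwise disjoint open sets. For each set of the refinement, cut down the corresponding $8\kappa$ bisections so that their ranges lie in it. We obtain $8\kappa^2=L$ families of bisections, each with pairwise disjoint ranges in $B,$ which together cover $C.$ Their sources cover $K.$
\end{proof}

\section{Oscillation zero and dynamical comparison}

Up to Theorem \ref{Tcomp}, we assume that $\G$ is minimal, that $\dim X\le d<\infty,$ and that $X$ has no isolated points. Then every orbit meets every non-empty open set in infinitely many points.

\begin{nota}\label{NM}
Fix a non-zero $e_0\in C_c(X)_+.$ Let $\M$ be the set of invariant Radon measures $\mu$ with $\int e_0\,d\mu=1.$ For a Borel set $E\subset X,$ put $\cp(E)=\sup_{\mu\in\M}\mu(E),$ with the value $0$ if $\M=\emptyset.$ We call $E$ \emph{null} if $\cp(E)=0.$

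By minimality, every compact set is covered by finitely many translates of any given non-empty open set. Hence $\cp$ is finite on compact sets, $\M$ is compact in the vague topology, and $\inf_{\mu\in\M}\mu(B)>0$ for each non-empty open $B.$ Also, a non-zero invariant Borel measure which is finite on some non-empty open set is a multiple of a member of $\M.$

The function $\mu\mapsto\mu(E)$ on $\M$ is upper semicontinuous if $E$ is compact, and lower semicontinuous if $E$ is open. We use Dini's theorem in the following form: if upper semicontinuous functions on $\M$ decrease to a limit which is everywhere negative, then one of them is everywhere negative.
\end{nota}

\begin{df}\label{Dtame}
A Borel set $E\subset\G$ is \emph{tame} if it is relatively compact and $s(\partial E)$ is null. Tame sets are closed under finite unions, differences, closures and interiors. The groupoid operations are continuous and open, and the saturation of a null set is null. So tame sets are also closed under inverses, products, $s$ and $r.$ If $E$ is tame, then $s_*1_E$ is locally constant off $s(\partial E).$

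If $E\subset X$ is tame, then $\mu\mapsto\mu(E)$ is continuous on $\M.$ In the language of \cite{Lin}, a positive function with tame open support has oscillation zero on the traces $\mu\circ\E.$
\end{df}

\begin{lem}\label{Lnull}
Let $k\ge0.$ A Borel set $N\subset X$ which meets every orbit in at most $k$ points is null.
\end{lem}

\begin{proof}
Fix a non-empty relatively compact open set $O$ and $l\in\N.$ We can partition $N$ into countably many Borel sets, each of which is moved by $l$ bisections onto $l$ pairwise disjoint subsets of $O.$ A point of $O$ lies in at most $k$ of all these images. Hence $l\mu(N)\le k\mu(O)$ for every $\mu\in\M.$ Let $l\to\infty.$
\end{proof}

\begin{lem}[cf.\ \cite{Lind} and \cite{Sz}]\label{Losc}
If $K\subset O\subset X,$ where $K$ is compact and $O$ is open, then there is a tame open set $V$ with $K\subset V\subset\overline V\subset O.$
\end{lem}

\begin{proof}
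Let $Z\subset X$ be compact, and let $\theta_0,\dots,\theta_d$ be maps given by open bisections, defined on $Z,$ such that the sets $\theta_i(Z)$ are pairwise disjoint. Consider the functions $g\in C_0(X,\R)$ for which $g\circ\theta_0,\dots,g\circ\theta_d$ have no common zero in $Z.$ They form an open set, which is dense by \ref{Ndim}(b) and Tietze's theorem. By second countability, countably many such systems account for all $(d+1)$-tuples of distinct points in a common orbit. By Baire's theorem, the functions which have at most $d$ zeros on each orbit are dense.

Choose a compact neighbourhood $Y\subset O$ of $K,$ and such a function $g$ with $g>0$ on $K$ and $g<0$ on $\partial Y.$ Put $V=\{x\in Y:g(x)>0\}.$ Then $V$ is open and $\partial V\subset g^{-1}(0).$ Apply Lemma \ref{Lnull}.
\end{proof}

\begin{df}\label{Dtower}
A \emph{tower} of height $l$ consists of trivializing open bisections $W_1,\dots,W_l$ and a tame set $V\subset X,$ called the base, such that $\overline V\subset\bigcap_is(W_i)$ and the \emph{levels} $\theta_{W_i}(V)$ are pairwise disjoint. The \emph{column} over $z\in V$ is $\{\theta_{W_i}(z):1\le i\le l\}.$ The \emph{arrows} of the tower are the elements of $\bigcup_{i,j}W_jVW_i^{-1}.$ A \emph{castle} is a finite family of towers, all of whose levels are pairwise disjoint. It is open if the bases are open. Replacing the bases by their interiors changes the levels only by null sets.

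By Lemma \ref{Losc} and second countability, we may fix a countable family ${\cal T}$ of towers such that every non-empty finite subset of an orbit is a column of some member of ${\cal T}.$
\end{df}

The following lemma takes the place of hereditary uniform property $\Gamma.$ It divides every tame set, not only the unit space.

\begin{lem}\label{Ldiv}
Let $D\subset X$ be tame, $n\in\N$ and $\ep>0.$ Then there are pairwise disjoint tame open sets $V_1,\dots,V_n\subset D$ such that $\cp(D\setminus\bigcup_iV_i)<\ep$ and such that, for each $i,$ some trivializing open bisection has source $V_1$ and range $V_i.$
\end{lem}

\begin{proof}
List the towers of height $n$ in ${\cal T}.$ Put $R_0=D.$ Obtain $R_k$ from $R_{k-1}$ by removing all columns of the $k$-th tower which are contained in $R_{k-1}.$ Each $R_k$ is tame. The set $\bigcap_kR_k$ meets each orbit in at most $n-1$ points, so it is null. By Dini's theorem, $\cp(R_k)<\ep$ for some $k.$ The columns removed up to this stage form a castle. Pass to the interiors of its bases, and let $V_i$ be the union of its $i$-th levels.
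\end{proof}

\begin{thm}\label{Tcomp}
Every minimal amenable groupoid $\G$ whose unit space has finite dimension has dynamical comparison.
\end{thm}

\begin{proof}
If $X$ has an isolated point, then $X$ is a single discrete orbit. The counting measure is then invariant, and the assertion is clear. So we assume that there are no isolated points. Let $L$ be as in Theorem \ref{Tbdd}. Note that $K\prec B$ as soon as $K\prec_LV$ and there are $L$ trivializing open bisections with source $V$ and with pairwise disjoint ranges in $B.$ Indeed, we multiply the $i$-th family on the left by the $i$-th bisection.

Suppose that $\M=\emptyset.$ Every non-empty open set $B$ admits a non-empty $V$ as above. By \ref{NM}, the hypothesis of Theorem \ref{Tbdd} for $K$ and $V$ is vacuous. So $K\prec B$ for every compact $K.$

Now suppose that $\M\ne\emptyset.$ We first show that, for compact $K'$ and tame open $B',$
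\begin{equation}\label{Eweak}
L\mu(K')<\mu(B')\ \text{ for all }\mu\in\M\quad\Longrightarrow\quad K'\prec B'.
\end{equation}
The difference $\mu(B')-L\mu(K')$ is lower semicontinuous, so it is bounded below by some $\ep>0.$ Apply Lemma \ref{Ldiv} to $B',$ $L$ and $\ep.$ Then $\mu(K')<\mu(V_1)$ for all $\mu\in\M.$ Hence $K'\prec_LV_1$ by Theorem \ref{Tbdd}, and \eqref{Eweak} follows.

Suppose that $\mu(K)<\mu(B)$ for all $\mu\in\M.$ By Lemma \ref{Losc} and Dini's theorem, there are tame open sets $D\supset K$ and $B_0\subset B,$ and $\dt>0,$ such that
$$
\mu(D)+2\dt<\mu(B_0)\quad\text{for all }\mu\in\M.
$$
Apply Lemma \ref{Ldiv} to $D,$ with $n$ large and $\ep$ small, and take the closures of the $n$ sets and of the remainder. This covers $D$ by compact tame sets $K_1,\dots,K_{n+1}$ such that
$$
L\cp(K_j)<\dt\qquad\text{and}\qquad\sum_{j=1}^{n+1}\mu(K_j)=\mu(D)\quad\text{for all }\mu\in\M.
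$$

We now hand on the reserve $\dt$ from piece to piece, as in Lemma 3.6 of \cite{Lin}. Suppose that we have a tame open set $B_{j-1}\subset B_0$ with
\begin{equation}\label{Eres}
\mu(B_{j-1})\ge\mu(B_0)-\sum_{i<j}\mu(K_i)-\frac{(j-1)\dt}{n+1}\quad\text{for all }\mu\in\M.
\end{equation}
The right side exceeds $\dt.$ So \eqref{Eweak} gives bisections $U_1,\dots,U_q$ which witness $K_j\prec B_{j-1}.$ By Lemma \ref{Losc}, we can partition $K_j$ into tame sets $E_i$ with $\overline{E_i}\subset s(U_i).$ By Lemma \ref{Losc} and Dini's theorem, there are tame open sets $O_i$ such that
$$
\overline{E_i}\subset O_i\subset\overline{O_i}\subset s(U_i)\qquad\text{and}\qquad\sum_{i=1}^q\cp(O_i\setminus E_i)<\frac{\dt}{n+1}.
$$
The bisections $U_iO_i$ still witness $K_j\prec B_{j-1}.$ Let $B_j$ be obtained from $B_{j-1}$ by removing the closures of their ranges. It is tame and open, and it satisfies \eqref{Eres} with $j+1$ in place of $j.$

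After $n+1$ steps, the bisections we have chosen have pairwise disjoint ranges in $B,$ and their sources cover $K.$
\end{proof}

We now turn to the associated \CA s.

\section{Pure infiniteness and $\Z$-stability}

\begin{thm}\label{Tdich}
Let $A$ be a separable simple nuclear \CA\ which has a Cartan subalgebra with finite dimensional spectrum. Write $A=C^*_r(\G,\Sigma)$ as in Theorem \ref{TCartan}. If $\G$ has a non-zero invariant Radon measure, then $A$ is stably finite. Otherwise $A$ is purely infinite.
\end{thm}

\begin{proof}
A non-zero invariant Radon measure $\mu$ has full support. So $\mu\circ\E$ is a faithful, densely defined, lower semicontinuous trace, and $A$ is stably finite.

Suppose that there is no such measure. Then $X$ is not a point, so $A\ne\mathbb{C}.$ Let $b,c\in A_+\setminus\{0\},$ and choose $g\lesssim c$ as in Lemma \ref{LCuntz}(2). By Theorem \ref{Tcomp} and Lemma \ref{LCuntz}(1), we have $ebe\lesssim e\lesssim g$ for all $e\in C_c(X)_+.$ Letting $e$ run through an approximate unit gives $b\lesssim c.$ Hence $A$ is purely infinite.
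\end{proof}

\begin{cor}\label{Cgroups}
Let a countable non-amenable group $G$ act amenably and minimally on a finite dimensional compact metrizable space $X.$ Then $X\prec B$ for every non-empty open set $B.$ If the action is also topologically free, then $C(X)\rtimes_rG$ is a Kirchberg algebra which satisfies the UCT.
\end{cor}

\begin{proof}
An amenable action of a non-amenable group has no invariant probability measure (see \cite{ADR}). Apply Theorems \ref{Tcomp}, \ref{Tdich} and \ref{TCartan} to the transformation groupoid.
\end{proof}

\begin{df}
We say that $\G$ is \emph{essentially free} if the set of points with non-trivial isotropy has measure zero for every invariant Radon measure. Principal groupoids are essentially free.
\end{df}

The next lemma is a version of the exhaustion argument of Connes, Feldman and Weiss \cite{CFW}. Tameness makes it uniform over $\M.$

\begin{lem}\label{Lcastle}
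Suppose that $\G$ is minimal, amenable and essentially free, and that $X$ is finite dimensional and has no isolated points. Let $S=S^{-1}\subset\G$ and $D\subset X$ be tame, with $s(S)\subset D,$ and let $\ep>0.$ Then there is an open castle with levels in $D$ whose \emph{exceptional set} $N$ is tame and satisfies $\cp(N)<\ep.$ Here $N$ consists of the points of $D$ outside the levels, together with the sources and ranges of those arrows of $S$ which are not arrows of the castle.
\end{lem}

\begin{proof}
Choose $\dt>0$ with $2\dt\cp(D)<\ep/2,$ and $p\ge1$ with $s_*1_S\le p.$ List ${\cal T}$ so that every member occurs infinitely often. Put $R_0=D.$

At stage $k,$ consider a column $F\subset R_{k-1}$ of the $k$-th tower. An \emph{exit} of $F$ is an arrow $\gamma\in S$ with $s(\gamma)\in F$ and $r(\gamma)\in R_{k-1}$ which is not an arrow of this tower. Obtain $R_k$ by removing from $R_{k-1}$ all such columns $F$ which have at most $\dt|F|$ exits. By Definition \ref{Dtame}, the removed columns lie over a tame subset of the base. So they form a tower, and $R_k$ is tame.

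We claim that $R=\bigcap_kR_k$ is null. Let $F\subset R$ be a non-empty finite subset of an orbit with trivial isotropy. It is a column of a tower which occurs infinitely often in our list, and every arrow between points of $F$ is an arrow of that tower. For large $k,$ the sets $R_{k-1}$ and $R$ agree on the finite set $r(SF).$ Since $F$ is never removed,
\begin{equation}\label{Eiso}
|\{\gamma\in S:\ s(\gamma)\in F,\ r(\gamma)\in R\setminus F\}|>\dt|F|.
\end{equation}
Choose $\xi$ as in Definition \ref{Dam} for $\overline S\cup\overline D$ and $\dt/(2p).$ Define
$$
u(\eta)=1_R(r(\eta))\,\xi(\eta),\qquad
u'(\eta)=1_R(r(\eta))\sum_{\gamma\in S,\ s(\gamma)=r(\eta)}|\xi(\eta)-\xi(\gamma\eta)|.
$$
Let $y$ have trivial isotropy. Apply \eqref{Eiso} to the sets $R\cap\{r(\eta):s(\eta)=y,\ \xi(\eta)>t\}$ and integrate over $t>0.$ This gives $s_*u'(y)\ge\dt\,s_*u(y).$ On the other hand, $r_*u=1_R$ and $r_*u'\le(\dt/2)1_R.$ Integrating against $\mu\in\M,$ we obtain $\dt\mu(R)\le(\dt/2)\mu(R).$ The claim follows.

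By Dini's theorem, $\cp(R_k)<\ep/2$ for some $k.$ Consider the castle removed in the first $k$ stages, and let $C$ be the set of all exits of its columns. Then $\int s_*1_C\,d\mu\le\dt\mu(D)$ for $\mu\in\M.$ Suppose that $\gamma\in S$ is not an arrow of the castle and has an endpoint outside $R_k.$ Looking at the first stage at which one of its endpoints is removed, we see that $\gamma$ or $\gamma^{-1}$ lies in $C.$ Thus $N\subset R_k\cup s(C)\cup r(C),$ and so $\cp(N)<\ep.$

Finally, pass to the interiors of the bases. This changes $N$ only by a null set, and $N$ is tame by Definition \ref{Dtame}.
\end{proof}

\begin{thm}\label{TZ}
Suppose that $\G$ is minimal, amenable, topologically principal and essentially free, and that $X$ is finite dimensional and has no isolated points. Then $A=C^*_r(\G,\Sigma)$ is $\Z$-stable for every twist $\Sigma.$

In particular, every separable simple non-elementary nuclear \CA\ which has a diagonal with finite dimensional spectrum is $\Z$-stable.
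\end{thm}

\begin{proof}
An isolated point in the spectrum of a diagonal gives a projection $q$ with $qAq=\mathbb{C}q,$ and a simple algebra with such a projection is elementary. So the second statement follows from the first and Theorem \ref{TCartan}.

For the first statement, $A$ is separable, simple and nuclear. It is non-elementary since it contains $C_0(X).$ We verify the conditions of Theorem \ref{THO}, building the order zero map from a castle as in \cite{K} and \cite{MW}. If $\M=\emptyset,$ then $A$ is purely infinite by Theorem \ref{Tdich}, and $\varphi=0$ will do. So assume that $\M\ne\emptyset.$

Let ${\cal F},$ $\ep,$ $n,$ $b$ and $c$ be given. By density and linearity, we may assume that each $a\in{\cal F}$ is a continuous section of norm at most one with compact support in a tame open bisection $U_a.$ Put $S=\bigcup_a(U_a\cup U_a^{-1}),$ and suppose that $\overline S$ is covered by $p$ open bisections. Choose $g\lesssim c$ as in Lemma \ref{LCuntz}(2). Choose $e\in C_c(X)$ with $0\le e\le1$ and
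\begin{equation}\label{Ee}
2\|b^{1/2}\|\,\|b^{1/2}-eb^{1/2}\|<\ep.
\end{equation}
Let $D$ be a tame open set which contains $\supp e\cup s(\overline S).$ Finally, choose an integer $m>3/\ep$ and $\dt>0$ such that
\begin{equation}\label{Edt}
2\dt\,(n(p+1))^m<\inf_{\mu\in\M}\mu(\{g>0\}).
\end{equation}

\emph{Step 1: a finite dimensional approximation.} Take an open castle from Lemma \ref{Lcastle} whose exceptional set $N$ satisfies $\cp(N)<\dt.$ Denote its bases by $V_t$ and its bisections by $W_{t,i}.$ Let $w_{t,i}$ be the restriction to $W_{t,i}V_t$ of a continuous section of modulus one over $W_{t,i}.$ In the Borel algebra of Definition \ref{Dtwist}, the $w_{t,i}$ are partial isometries with orthogonal ranges, and $w_{t,i}^*w_{t,i}=1_{V_t}.$

For $a\in{\cal F},$ let $a_0$ be the restriction of $a$ to the arrows of the castle. Then
$$
a-a_0=1_N(a-a_0)\qquad\text{and}\qquad a_0=\sum_{t,i,j}w_{t,j}\,f^a_{t,j,i}\,w_{t,i}^*,
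$$
where each $f^a_{t,j,i}$ is a function on $V_t$ which extends continuously to $\overline{V_t}.$ Subdivide the bases into finitely many tame sets and pass to their interiors. This changes $N$ only by a null set. In this way we may assume that each $f^a_{t,j,i}$ varies by less than $\ep/3,$ and that each $W_{t,j}V_tW_{t,i}^{-1}$ is contained in $U_a$ or is disjoint from it. Replace each $f^a_{t,j,i}$ by one of its values. We obtain a linear combination $a_1$ of the matrix units $w_{t,j}w_{t,i}^*.$ Both $a_0$ and $a_1$ are supported in the bisection $U_a,$ so $\|a_0-a_1\|\le\ep/3.$

\emph{Step 2: dividing the bases.} Apply Lemma \ref{Ldiv} to each $V_t.$ We obtain disjoint open sets $V_{t,1},\dots,V_{t,n}\subset V_t,$ and continuous sections $v_{t,k}$ of modulus one over open bisections with source $V_{t,1}$ and range $V_{t,k}.$ Extend these sections by zero. For the matrix units $e_{k,l}$ of $M_n,$ define
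$$
\psi(e_{k,l})=\sum_{t,i}w_{t,i}\,v_{t,k}v_{t,l}^*\,w_{t,i}^*.
$$
Then $\psi$ is a $*$-homomorphism. Its image commutes with every $w_{t,j}w_{t,i}^*,$ and hence with every $a_1.$ We have $\psi(1)=1_P$ for an open set $P\subset D.$ By choosing the errors in Lemma \ref{Ldiv} small enough, we may assume that the compact set
$$
Y_0=(\overline D\setminus P)\cup\overline N
$$
satisfies $\cp(Y_0)<2\dt.$

Each $\psi(e_{k,l})$ is continuous of modulus one on an open bisection, and is zero elsewhere. These bisections identify $P$ with $P_1\times\{1,\dots,n\},$ where $\psi(e_{1,1})=1_{P_1}.$ We call the sets $\{x\}\times\{1,\dots,n\}$ the \emph{classes}.

\emph{Step 3: staggered cut-offs.} We construct functions $h_1,\dots,h_m$ and compact sets $Y_0\subset Y_1\subset\cdots\subset Y_m\subset\overline D$ with $\cp(Y_j)<\dt_j,$ where $\dt_j=2\dt(n(p+1))^j.$

Given $Y_{j-1},$ let $O_j$ be the union of the classes which miss $Y_{j-1}.$ It is open, and $\cp(\overline D\setminus O_j)<n\dt_{j-1}.$ By Dini's theorem, there is an open union of classes $O'_j,$ with compact closure in $O_j,$ such that $C_j=\overline D\setminus O'_j$ satisfies $\cp(C_j)<n\dt_{j-1}.$ Choose $h_j\in C_c(O_j),$ constant on each class, with $0\le h_j\le1$ and $h_j=1$ on $O'_j.$ Put $Y_j=C_j\cup r(\overline SC_j).$ Then $\cp(Y_j)<\dt_j.$

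Put $h=\frac1m\sum_{j=1}^mh_j.$ Then $h=0$ on $N$ and $h=1$ on $O'_m.$ Let $x$ and $x'$ be the endpoints of an arrow in $S.$ If $h_{j+1}$ is non-zero at one of them, then that point is not in $Y_j.$ So both points lie in $O'_j,$ and $h_j(x)=h_j(x')=1.$ Hence $h_j(x)\ne h_j(x')$ for at most one $j.$ It follows that
\begin{equation}\label{Eh}
\|[h,a]\|\le1/m<\ep/3\quad\text{for all }a\in{\cal F}.
\end{equation}

\emph{Step 4: the order zero map.} Define $\varphi(y)=h\psi(y)$ for $y\in M_n.$ Since $h\in C_c(P),$ each $\varphi(e_{k,l})$ is a continuous section with compact support. Since $h$ is constant on classes, it commutes with $\psi(M_n).$ So $\varphi:M_n\to A$ is a c.p.c.\ order zero map, and $\varphi(1)=h.$

Let $a\in{\cal F}.$ We have $h(a-a_0)=0,$ and $a_1$ commutes with $\psi(M_n).$ Therefore
$$
[\varphi(y),a]=h\,[\psi(y),a_0-a_1]+[h,a]\,\psi(y).
$$
By Step 1 and \eqref{Eh}, this has norm less than $\ep$ when $\|y\|\le1.$

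The function $e(1-h)e$ is supported in $C_m.$ By \eqref{Edt} and Theorem \ref{Tcomp}, $C_m\prec\{g>0\}.$ Hence, by \eqref{Ee} and Lemma \ref{LCuntz}(1),
$$
(b^{1/2}(1-h)b^{1/2}-\ep)_+\lesssim b^{1/2}e(1-h)eb^{1/2}\lesssim e(1-h)e\lesssim g\lesssim c.
$$
Theorem \ref{THO} now applies.
\end{proof}

\begin{rem}
The dimension hypothesis cannot be dropped from Theorem \ref{TZ}: Giol and Kerr \cite{GK} constructed minimal homeomorphisms of infinite dimensional spaces whose crossed products are not $\Z$-stable. We do not know whether it can be dropped from Corollary \ref{Cgroups} for every non-amenable group. For the groups treated in \cite{GGKN}, it can.

For the transformation groupoid of a free minimal action of an amenable group on a compact space, with the trivial twist, Theorem \ref{TZ} is the result of \cite{GL} recalled in the introduction. The proof above does not use that result.
\end{rem}

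Combining Theorem \ref{TZ} with the models of \cite{Li}, we obtain a description of the unital stably finite classifiable \CA s.

\begin{cor}\label{Cclass}
Let $A$ be a unital, stably finite, infinite dimensional, separable simple nuclear \CA. The following two conditions are equivalent:

{\rm (1)} $A$ has a diagonal with finite dimensional spectrum;

{\rm (2)} $A$ is $\Z$-stable and satisfies the UCT.
\end{cor}

\begin{proof}
The implication (1) $\Rightarrow$ (2) follows from Theorems \ref{TZ} and \ref{TCartan}. The converse is due to X. Li \cite{Li}. Using the classification theorem, he realizes every such algebra by a twist over a principal groupoid with finite dimensional unit space.
\end{proof}

\end{document}
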